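\documentclass[10pt]{amsproc}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Op}{\mathcal{S}}
\newcommand{\M}{\mathsf{M}}

\title[On the interior of all projections of self-similar sets]
{On the interior of all projections of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

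\begin{abstract}
We show that, for almost every choice of rotations, a self-similar set in $\R^d$ of Hausdorff dimension greater than $k$ has nonempty interior in \emph{every} $k$-dimensional projection, and in every image under a $C^1$ submersion to $\R^k$. This property is stable under perturbation. The contraction ratios and fixed points are arbitrary, and no separation is assumed. In the plane the exceptional tuples of angles form a set of zero length, whatever the number of maps.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Self-similar sets and their projections}
Let $1\le k<d$. If a Borel set in $\R^d$ has Hausdorff dimension greater than $k$, then almost all of its projections to $k$-planes have positive measure \cite{Marstrand,Mattila}. To produce interior points, the classical Fourier argument needs dimension greater than $2k$ \cite{PeresSchlag}. For self-similar sets one hopes for two improvements: the threshold for interior should be $k$, and there should be no exceptional projections.

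Much is known if interior is replaced by dimension or measure. When the rotations are dense, every projection has the expected dimension \cite{PeresShmerkin,HS,FJ,Farkas}. A planar self-similar set of dimension greater than $1$ has projections of positive length outside a zero-dimensional set of directions \cite{SS}. Rapaport \cite{Rap2} obtained absolute continuity in every direction for homogeneous, strongly separated planar systems outside a small set of parameters, and showed that dense rotations alone do not suffice for this \cite{Rap1}. Recently Jin and Sahlsten proved that every projection has positive measure if $d\ge3$ and the rotations are dense \cite{JS1}. In the plane they need a Diophantine condition and a larger lower bound on the dimension \cite{JS2}.

Less is known about interior. Algom, Rodriguez Hertz and Wang \cite{ARW} obtain intervals in all projections to lines when the correlation dimension exceeds $2$ and the rotations have a large spectral gap. At the threshold $1$, Takahashi \cite{Takahashi} showed that a planar self-similar set with the open set condition can be perturbed so that its projections contain intervals outside a set of directions of small measure. His perturbation moves the maps of a high iterate independently, so the number of generators grows as the perturbation shrinks. He left open whether one can succeed by perturbing the given generators.

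We answer this question, for all directions at once and in all dimensions. Moreover, almost every perturbation of the rotations works. As in \cite{Takahashi}, interior comes from a recurrent set, a device due to Moreira and Yoccoz \cite{MY} and used for projections in \cite{MS}. Their probabilistic argument needs a large supply of independent parameters, which we do not have. We replace it by a version of the Erd\H{o}s--Kahane argument \cite{Erdos,Kahane} that is localized to a slice of the set. The resulting exceptional set has such high codimension that we can afford a union over all directions.

\subsection{Main results}
Fix a finite alphabet $\A$, ratios $r_a\in(0,1)$, and points $\zeta_a\in\R^d$ that are not all equal. For $u=(O_a)_{a\in\A}$ in $\mathcal{P}=\mathrm{O}(d)^{\A}$, let $\mathcal{F}^u$ be the iterated function system (IFS)
\[
f_a(z)=r_aO_a(z-\zeta_a)+\zeta_a\qquad(a\in\A),
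\]
and let $K^u$ be its attractor. We say that $u$ has \emph{dense rotations} if the closed group generated by the $O_a$ contains $\SO(d)$.

\begin{dfn}
An IFS $\mathcal{F}$ of similarities has \emph{$k$-stable interior} if the following holds for the attractor $K$ of every IFS of similarities sufficiently close to $\mathcal{F}$, with the same alphabet. Whenever $\Phi$ is a $C^1$ map to $\R^k$, defined near $z\in K$, and $D\Phi(z)$ is surjective, the point $\Phi(z)$ lies in the closure of the interior of $\Phi(K)$.
\end{dfn}

This is an open condition, analogous to the blender property of \cite{BD}. It implies that every projection of $K$ to a $k$-plane is the closure of its interior. For $k=1$ it also implies that every pinned distance set of $K$ contains an interval.

\begin{thm}\label{thm1}
Let $1\le k<d$. Let $E$ be the set of $u\in\mathcal{P}$ with dense rotations and $\dim_H K^u>k$ for which $\mathcal{F}^u$ does not have $k$-stable interior. Then
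\begin{equation}\label{bound}
\dim_H E\le \tfrac12(d-1)(d-2)+k+(k-1)(d-k).
\end{equation}
\end{thm}

The right-hand side does not depend on the number of maps. It is at most $(d-1)(3d-1)/4$, whereas $\dim\mathcal{P}\ge d(d-1)$. In the plane it equals $1$, and we can say more.

\begin{thm}\label{thm2}
Let $d=2$. The set of $u\in\SO(2)^{\A}$ such that $\dim_H K^u>1$ and $\mathcal{F}^u$ does not have $1$-stable interior has zero one-dimensional Hausdorff measure.
\end{thm}

Thus it is enough to turn a single map by a typical angle. One may also turn all the maps by the same angle, so homogeneous systems are covered.

\begin{cor}\label{cor}
The set of $u\in\SO(d)^{\A}$ with $\dim_HK^u>k$ is open, and $\mathcal{F}^u$ has $k$-stable interior on an open subset of it of full measure. For $d=2$ the same holds in $\mathrm{O}(2)^{\A}$. In particular, the generators of any planar self-similar set of dimension greater than $1$ can be turned by arbitrarily small angles so that every projection of the new attractor contains an interval.
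\end{cor}

\begin{rem}
The threshold $k$ cannot be lowered, since projections do not increase dimension. Our results concern typical rotations. We do not decide whether dense rotations alone imply interior when $d\ge3$.
\end{rem}

\subsection{Structure of the paper}
Section \ref{recurrence} gives a criterion for stable interior in terms of a transfer operator. In Section \ref{outline} we state the key proposition and deduce the main results from it. The weights of the transfer operator are constructed in Section \ref{construct}, and the key proposition is proved in Section \ref{key}.

\section{Projections of self-similar sets and recurrent sets}\label{recurrence}

\subsection{Renormalization}
After rescaling, all the maps $f_a$ send the closed unit ball $B$ into its interior, for every $u$. For a word $w$ write $f_w(z)=r_wO_wz+b_w$, so that $|b_w|\le1$. Put $G=\SO(d)$, with a bi-invariant Riemannian metric and Haar probability measure $dg$. Let $\pi$ and $\pi'$ be the projections to the first $k$ and the last $d-k$ coordinates. A pair $(g,x)\in G\times\R^k$ represents the plane $\{z:\pi gz=x\}$. If $O_w\in G$, the preimage of this plane under $f_w$ is represented by
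\[
T_w(g,x)=\bigl(gO_w,\ r_w^{-1}(x-\pi gb_w)\bigr).
\]

\subsection{Recurrent sets}
\begin{dfn}
A compact set $\mathcal{L}\subset G\times\R^k$ is \emph{recurrent} if its interior meets $\{g\}\times\R^k$ for every $g\in G$, and every point of $\mathcal{L}$ is sent into the interior of $\mathcal{L}$ by some $T_w$ with $w$ nonempty.
\end{dfn}

\begin{prop}\label{rec}
An IFS with a recurrent set has $k$-stable interior.
\end{prop}

\begin{proof}
By compactness there are $\epsilon>0$ and finitely many words, with ratios at least $r$, such that each point of $\mathcal{L}$ is sent by one of them to a point whose closed $\epsilon$-neighbourhood lies in $\mathcal{L}$. So $\mathcal{L}$ remains recurrent for nearby systems, and it suffices to consider the given one.

Composing $\Phi$ with a linear isomorphism, we may assume that $D\Phi(z)=\pi g'$ with $g'$ orthogonal. Let $v$ be a long word with $z\in f_v(K)$. Then $\Psi=r_v^{-1}\Phi\circ f_v$ satisfies $\|D\Psi-\pi g\|\le\epsilon r$ on $B$, where $g=g'O_v$. We may assume $g\in G$, since the sign of the last row does not affect $\pi g$.

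Take $y$ in the nonempty open set where $(g,y-\Psi(0))\in\operatorname{int}\mathcal{L}$, and put $\ell_w=(gO_w,r_w^{-1}(y-\Psi(b_w)))$. If $w'$ is one of the chosen words, then $\ell_{ww'}$ is within $\epsilon$ of $T_{w'}\ell_w$. Hence there are arbitrarily long words with $\ell_w\in\mathcal{L}$, and therefore $y\in\Psi(K)$. So $\Phi(f_v(K))$ has interior, for all long enough $v$.
\end{proof}

Consider a finite family of words $W$ with $O_W\in G$ and $r_W\le1/3$, and continuous weights $p_W\colon G\to[0,1]$ with $\sum_Wp_W=1$. Define the transfer operator
\begin{equation}\label{operator}
\Op h(g,x)=\sum_Wp_W(g)\,r_W^{-k}\,h(T_W(g,x)).
\end{equation}
Fix a smooth radial function $\varphi\colon\R^k\to[0,1]$ that equals $1$ for $|x|\le2$ and $0$ for $|x|\ge3$. For $j\ge1$ the function $\Op^j\varphi$ vanishes for $|x|>2$, and $\int\Op^j\varphi(g,x)\,dx=\int\varphi$ for every $g$.

\begin{lem}\label{criterion}
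If $\sup|\Op^{M+1}\varphi-\Op^M\varphi|\le 1/(10M)$ for some $M\ge2$, then there is a recurrent set.
\end{lem}

\begin{proof}
Let $\epsilon=1/(10M)$, $\theta=1-1/M$ and $\epsilon_j=2\epsilon\theta^{-j-1}$ for $0\le j<M$. Then $\epsilon_j\le8\epsilon<1/M$. Put
\[
h=\Op^M\varphi-\sum_{j<M}\epsilon_j\Op^j\varphi .
\]
We have $\Op^{M+1}\varphi\ge\Op^M\varphi-\epsilon\varphi$, $\epsilon_{j-1}=\theta\epsilon_j$ and $1-\epsilon_{M-1}\ge\theta$. It follows that $\Op h\ge\theta h+\epsilon\varphi$. Let $\mathcal{L}$ be the closure of $\{h>0\}$. On $\mathcal{L}$ we have $h\ge0$ and $\varphi=1$, so $\Op h>0$ there, and some $T_W$ leads into $\{h>0\}$. Finally, $\int h(g,x)\,dx>0$ for every $g$.
\end{proof}

\section{Outline of the proof of the main theorems}\label{outline}

\subsection{Perturbation}
Fix $u_0\in\mathcal{P}$ with dense rotations and $\dim_HK^{u_0}>k$. Put
\[
N=\dim\mathcal{P},\qquad N_0=\tfrac12(d-1)(d-2),\qquad P=N-N_0+d-k.
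\]
We identify a neighbourhood of $u_0$ with a ball in $\R^N$. A dot denotes the derivative at $u_0$ along a vector $\dot u\in\R^N$. We call $\dot u$ \emph{trivial} for a set of words $\W$ if it acts on them as an infinitesimal conjugation. This means that there is a vector field $X(z)=Yz+\lambda z+b$, with $Y$ skew-symmetric and $\lambda\in\R$, such that
\begin{equation}\label{trivial}
\dot f_w=X\circ f_w-r_wO_wX\qquad(w\in\W).
\end{equation}

\begin{lem}\label{subsystem}
There is a finite set of words $\W$ with the following properties at $u_0$.
\begin{itemize}
\item[(i)] Its words are rearrangements of one another, so they have a common ratio $\rho_0\le1/3$. They end with the same two letters, whose fixed points differ.
\item[(ii)] The $O_w$, $w\in\W$, lie in $G$ and generate a dense subgroup.
\item[(iii)] The self-similar measure $\mu$ of $\{f_w\}_{w\in\W}$ with equal weights satisfies $\mu(B(z,r))\le Cr^{k'}$ for some $k'>k$.
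\item[(iv)] The vectors that are trivial for $\W$ form a space of dimension at most $N_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Lambda_i$ be the group generated by the orientation-preserving isometries $f_v[f_a,f_{a'}]f_v^{-1}$, where $a,a'\in\A$ and $|v|\le i$. Contractions with different fixed points do not commute, so $\Lambda_0$ is nontrivial.

We call the case where $d=2$ and all $O_a\in G$ \emph{abelian}, and there we put $i=1$. In the other cases we choose $i\ge1$ so that the rotation parts of $\Lambda_i$ are dense in $G$. To see that this is possible, note that the $O_v$ are dense in the closed group generated by the $O_a$. So the closure of the rotation parts of $\bigcup_i\Lambda_i$ is normal in that group with abelian quotient, and hence equals $G$. For $d=2$ the rotation parts do not depend on $i$. For $d\ge3$, every dense subgroup of $\SO(d)$ contains a finitely generated dense subgroup \cite[Corollary 2.5]{BG}, as is also used in \cite{JS1}.

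Fix $k<k_2<k_1<\dim_HK^{u_0}$. For arbitrarily small $r$, the set $K^{u_0}$ contains $r^{-k_1}$ points more than $r$ apart. They lie in disjoint balls $f_v(B)$ with $r_v$ comparable to $r$. By pigeonholing the letter counts, we find a set $\mathcal{V}$ of at least $r^{-k_2}$ of these words that are rearrangements of one another. Fix $v_0\in\mathcal{V}$, and a word $y_0$, independent of $r$, that contains each letter at least $i+3$ times. Put
\[
\W=\{y_0vv_1:v\in\mathcal{V}\}\cup\{yv_0v_1:y\text{ a rearrangement of }y_0\}.
\]
Here $v_1$ has length $2$ or $3$ and ends as required in (i). It is chosen to make the determinants positive and, in the abelian case, to make the common rotation irrational. The group generated by the $f_w$ contains $f_yf_{y'}^{-1}$ for all rearrangements $y,y'$ of $y_0$, so it contains $\Lambda_{i+1}$. This gives (ii). A ball of radius $\rho_0$ meets at most $C$ of the balls $f_w(B)$, with $C$ independent of $r$. By induction $\mu(B(z,\rho_0^n))\le(C/|\W|)^n$, which gives (iii) for small $r$.

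Let $\dot u$ be trivial, with field $X$, and conjugate a curve of systems with velocity $\dot u$ by the flow of $-X$. Along the new curve the $f_w$, and hence the generators of $\Lambda_{i+1}$, have derivative zero. If $h$ is a generator of $\Lambda_i$, then $h$ and $f_ahf_a^{-1}$ both have derivative zero. So the field $X_a=(Df_a)^{-1}\dot f_a$, computed along the new curve, is invariant under $\Lambda_i$. Its linear part $Y_a$ is skew-symmetric.

If $d\ge3$, then $Y_a$ commutes with $G$, so $Y_a=0$. If $d=2$ and $Y_a\neq0$, then $\Lambda_1$ fixes the unique zero of $X_a$. This is the only fixed point of $\Lambda_0$, and $f_{a'}\Lambda_0f_{a'}^{-1}\subset\Lambda_1$, so it is fixed by every $f_{a'}$, which is impossible. Thus $Y_a=0$ in all cases.

In the abelian case conjugation does not change the $O_a$, so $\dot u=0$. Otherwise the constant field $X_a$ is invariant under dense rotations and vanishes. Then \eqref{trivial} holds for all single letters along the original curve, and $X$ determines $\dot u$. Since $\dot f_a(\zeta_a)=0$, we get $X(\zeta_a)=0$ for all $a$. The fields $X$ that vanish at two given points form a space of dimension $N_0$.
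\end{proof}

From now on the elements of $\W$ are treated as letters.

\subsection{Outline of the proof}
Let $G_0=\SO(k)\times\SO(d-k)$, a subgroup of $G$ of codimension $k(d-k)$. The implied constant in $O(\eta)$ always depends only on $d$ and $|\A|$. The notation $\lesssim$ allows constants that depend on all the choices made, but not on $M$. The following estimate is proved in Section \ref{key}.

\begin{prop}\label{key_prop}
For every small $\eta>0$ there are a closed ball $U$ around $u_0$, an integer $\ell$, a number $\beta\in(0,\eta)$, and smooth weights $p_W$, $W\in\W^\ell$, invariant under left multiplication by $G_0$, with the following property. Let $\psi(u,g,x)$ be smooth, vanish for $|x|\ge3$, and satisfy $\int\psi\,dx=0$ for all $u,g$. Let $\Op_u$ be the operator \eqref{operator} at the parameter $u$, and put
\[
F_M(u,\cdot,\cdot)=\Op_u^M\psi(u,\cdot,\cdot),\qquad\delta=\rho_0^{\ell M}.
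\]
Then, for all large $M$,
\begin{itemize}
\item[(a)] $|F_M|+\delta|\nabla F_M|\le\delta^{-\eta}$ on $U\times G\times\R^k$;
\item[(b)] the set where $|F_M|>\delta^\beta$ has measure at most $\delta^{P-O(\eta)}$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $u_0\in E$, take $\psi=\Op_u\varphi-\varphi$, and let $U'$ be the ball concentric with $U$ of half the radius. Suppose $u\in E\cap U'$. By Proposition \ref{rec} and Lemma \ref{criterion}, for every large $M$ there is $(g,x)$ with
\[
|F_M(u,g,x)|>1/(10M)>4\delta^\beta .
\]
The same holds at $(u,hg,h'x)$ for all $h=(h',h'')\in G_0$. Put $\varrho=\delta^{1+3\eta}$. By (a), we have $|F_M|>\delta^\beta$ on the $\varrho$-neighbourhood of this orbit, which has measure $\gtrsim\varrho^{N+k(d-k)+k}$. These neighbourhoods are disjoint for $3\varrho$-separated values of $u$. By (b), a $3\varrho$-separated subset of $E\cap U'$ has at most
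\[
\delta^{P-N-k(d-k)-k-O(\eta)}
\]
points. Now $N+k(d-k)+k-P$ is the right-hand side of \eqref{bound}. So \eqref{bound} holds for $E\cap U'$ up to an error $O(\eta)$. Cover $E$ by countably many such balls, and let $\eta\to0$.
\end{proof}

For Theorem \ref{thm2} we gain a little more from a sparse convolution factor, in the spirit of \cite{Shmerkin}.

\begin{proof}[Proof of Theorem \ref{thm2}]
Only countably many $u\in\SO(2)^\A$ lack dense rotations. So it suffices to show that $E$ has dimension less than $1$ near each $u_0\in E\cap\SO(2)^\A$.

All $w\in\W$ have the same linear part $\rho_0O$, where $O=O(u)$ is irrational at $u_0$. Exchanging the last two letters of $w$ adds to $f_w$ a vector $b=b(u)\ne0$ that does not depend on $w$. Let $\Op'_u$ be the operator obtained by replacing each $W\in\W^\ell$ by its $2^\ell$ variants, each with weight $2^{-\ell}p_W$. With $\psi=\Op'_u\varphi-\varphi$ we have
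\[
(\Op_u')^M\psi(u,g,x)=\int F_M(u,g,x-y)\,d\nu_{u,g}(y),
\]
where $\nu_{u,g}$ is the law of $\sum_{i<\ell M}\epsilon_i\rho_0^i\,\pi gO^ib$ and the $\epsilon_i$ are independent and uniform in $\{0,1\}$.

Of any two consecutive numbers $|\pi gO^ib|$, one is bounded below, uniformly in $g$ and in $u$ near $u_0$. So we can select a set of indices with bounded gaps along which the coefficients $\rho_0^i|\pi gO^ib|$ are comparable to $\rho_0^i$ and decrease by a factor at least $3$. Conditioning on the other $\epsilon_i$, we see that $\nu_{u,g}$ gives mass $\lesssim\delta^c$ to intervals of length $\delta$. Here $c>0$ does not depend on $\eta$.

If $u\in E\cap U'$, then by Lemma \ref{criterion} the integral exceeds $4\delta^\beta$ in modulus for some $(g,x)$. By (a), the set of $y$ with $|F_M(u,g,x-y)|>3\delta^\beta$ has $\nu_{u,g}$-mass at least $\delta^{2\eta}$. It therefore contains $\gtrsim\delta^{2\eta-c}$ points that are $\delta$-separated. Each of them gives a $\varrho$-ball in $U\times G\times\R$ on which $|F_M|>\delta^\beta$. Since $P=N+1$, counting as before gives $\dim_H(E\cap U')\le1-c+O(\eta)$.
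\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The construction of $\mathcal{V}$ in Lemma \ref{subsystem} did not use dense rotations. The balls $f_v(B)$, $v\in\mathcal{V}$, stay disjoint for nearby $u$, so the condition $\dim_HK^u>k$ is open. Almost every pair in $\SO(d)$ generates a dense subgroup \cite{Auerbach}, and almost every pair in $\mathrm{O}(2)$ generates an irrational rotation. Now apply Theorem \ref{thm1}.
\end{proof}

\section{Construction of the weights}\label{construct}

Let $\X=U\times G$ and $D=\dim\X$. Tangent vectors at $s=(u,g)$ are written $(\dot u,Y)$, where $Y\in\mathfrak{so}(d)$ stands for $Yg$. For a word $v$ put $s_v=(u,gO_v(u))$. For $\omega\in\Omega=\W^{\mathbb N}$, let $b_\omega(u)$ be the point coded by $\omega$. The derivatives of $b_v(u)$ of order at most $2$ are bounded uniformly over all finite and infinite words $v$. For a unit vector $\xi\in\R^k$, let $J_{s,\xi}(v)\in\R^D$ be the differential at $s$ of
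\[
(u,g)\mapsto\langle\xi,\pi gb_v(u)\rangle .
\]

\begin{dfn}
A set of words is \emph{$\gamma$-flat at $s$} if, for some $\xi$, its vectors $J_{s,\xi}(v)$ lie within distance $\gamma$ of an affine subspace of dimension $P-1$. Every set is $\infty$-flat.
\end{dfn}

We shall choose weights that only charge words along which the slices are neither heavy nor flat.

\subsection{Typical slices are not flat}
In this subsection $u=u_0$ and $z_\omega=b_\omega(u_0)$. Let $\nu$ be the uniform Bernoulli measure on $\Omega$. Since $\mu$ has finite $k$-energy, $\pi g\mu$ has a density $h_g$ for almost every $g$, and $\int\|h_g\|_2^2\,dg<\infty$ \cite[Theorem 9.7]{Mattila}. Let $\sigma_{g,x}$ be the conditional measure of $\nu$ given $\pi gz_\omega=x$. We write $\sigma_{g,\omega}$ for $\sigma_{g,\pi gz_\omega}$. We need three facts.

First, the map $\Theta(g,a\omega)=(gO_a,\omega)$ preserves $dg\,d\nu$ and is ergodic, by Lemma \ref{subsystem}(ii). Almost surely, conditioning $\sigma_{g,a\omega}$ on the cylinder $[a]$ and shifting gives $\sigma_{gO_a,\omega}$.

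Second, with $g_1=gO_a$ and $V_a=\dot O_aO_a^{-1}$, we have
\begin{equation}\label{zoom}
gz_{a\omega}=gb_a+\rho_0g_1z_\omega,\qquad
g\dot z_{a\omega}=g\dot b_a+\rho_0(gV_ag^{-1})g_1z_\omega+\rho_0g_1\dot z_\omega .
\end{equation}
Hence $J_{(u_0,g),\xi}(a\omega)$ is an invertible affine function of $J_{(u_0,g_1),\xi}(\omega)$.

Third, write $\Delta z=z_\omega-z_{\omega'}$, and let $H_{\Delta z}$ be the uniform probability measure on $\{g:\pi g\Delta z=0\}$. As measures on $G\times\Omega^2$,
\begin{equation}\label{pair}
\Bigl(\int h_g(x)^2\,\sigma_{g,x}\times\sigma_{g,x}\,dx\Bigr)dg
=\mathrm{const}\cdot|\Delta z|^{-k}\,dH_{\Delta z}(g)\,d\nu(\omega)\,d\nu(\omega').
\end{equation}
Indeed, both sides are, up to a constant, the weak limit as $r\to0$ of the measures $r^{-k}\varphi(\pi g\Delta z/r)\,dg\,d\nu\,d\nu$. For the left side, test against product functions and use the $L^2$ bound. For the right side, integrate in $g$ first and use the finiteness of the energy.

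\begin{lem}\label{nonflat}
For almost every $(g,\omega)$, every set that is $0$-flat at $(u_0,g)$ has $\sigma_{g,\omega}$-measure zero.
\end{lem}

\begin{proof}
\emph{Step 1: slices span.} Consider the span of the vectors $\pi'g\Delta z$, over all pairs in $\supp\sigma_{g,\omega}$. By \eqref{zoom} it can only decrease under $\Theta$. It is therefore invariant, and almost surely constant. Multiplying $g$ on the left by $\SO(d-k)$ shows that it is $\{0\}$ or $\R^{d-k}$, and \eqref{pair} excludes $\{0\}$.

\emph{Step 2: a linear relation.} Let $\theta(g,\omega)$ be the largest $\sigma_{g,\omega}$-measure of a $0$-flat set. The maximum is attained, by compactness. Suppose that $\theta>0$ on a set of positive measure. At $\sigma_{g,x}$-almost every point of a closed $0$-flat set, the conditional measure of this set in the cylinders around the point tends to $1$. So $\theta\circ\Theta^j\to1$ on a set of positive measure, and by ergodicity almost everywhere. As $\Theta$ preserves the measure, $\theta=1$ almost everywhere.

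Thus, for some $\xi$, the functions $J_{(u_0,g),\xi}(\cdot)(\dot u,Y)$ on $\supp\sigma_{g,\omega}$ span a space of dimension less than $P$ modulo constants. Those with $\dot u=0$ are the linear functions of $\pi'gz$, which by Step 1 contribute exactly $d-k$ dimensions. Fix a complement $\mathcal{D}$ of the space of trivial vectors, so that $\dim\mathcal{D}\ge P-(d-k)$. It follows that there are a unit vector $\dot u\in\mathcal{D}$ and a vector $A\in\R^{d-k}$ with
\begin{equation}\label{relation}
\langle\xi,\pi g\Delta\dot z\rangle=\langle A,\pi'g\Delta z\rangle
\quad\text{for all pairs in }\supp\sigma_{g,\omega}.
\end{equation}
The pairs $(\xi,\dot u)$ for which such an $A$ exists form a nonempty compact set. By \eqref{zoom} this set can only increase under $\Theta$, so it is almost surely constant. Fix $(\xi,\dot u)$ in it. By Step 1, the vector $A=A(g,\omega)$ is uniquely determined.

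\emph{Step 3: the rotations move by a conjugation.} For $Y\in\mathfrak{so}(d)$ define $\Xi(Y)\in\R^{d-k}$ by $\langle\Xi(Y),y\rangle=\langle\xi,\pi Y(0,y)\rangle$. By \eqref{zoom} and \eqref{relation},
\[
A-A\circ\Theta^j=\Xi(gY_jg^{-1}),\qquad Y_j=\dot O_{\omega|j}O_{\omega|j}^{-1}.
\]
The laws of the left side form a tight family. For $Y\ne0$ the function $g\mapsto\Xi(gYg^{-1})$ is not identically zero. By compactness there is $c>0$ such that its norm is at least $c|Y|$ with probability at least $c$, for every $Y$. Since $g$ is independent of $Y_j$, the laws of the $Y_j$ are tight.

Now $Y_j$ is the image of $0$ under a random composition of the isometries $I_a(Y)=V_a+O_aYO_a^{-1}$. So these isometries have a stationary probability measure. Its convolution with a radial bump function is continuous, vanishes at infinity, and is the average of its compositions with the $I_a^{-1}$. The compact set where it is maximal is therefore invariant, and the circumcentre $Y_*$ of this set is fixed by every $I_a$. That is, $V_a=Y_*-O_aY_*O_a^{-1}$.

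It follows that $A-\Xi(gY_*g^{-1})$ is $\Theta$-invariant, and so equal to a constant $A_*$. If $d=2$, then $Y_*$ is arbitrary and we choose it so that $A_*=0$.

\emph{Step 4: the perturbation is trivial.} Put $v_\omega=\dot z_\omega-Y_*z_\omega$. By \eqref{relation} and \eqref{pair}, for almost every pair $(\omega,\omega')$ we have
\[
\langle\xi,\pi g\Delta v\rangle=\langle A_*,\pi'g\Delta z\rangle\quad\text{whenever }\pi g\Delta z=0 .
\]
Let $\mathbf{n}\perp\Delta z$ be a unit vector. If $d\ge3$, there are two such $g$ that agree on $\Delta z$ and send $\mathbf{n}$ to $(\xi,0)$ and to $-(\xi,0)$. If $d=2$, the right side is zero. In both cases $\langle\mathbf{n},\Delta v\rangle=0$. By continuity, $\Delta v\wedge\Delta z=0$ for all pairs.

Subtract $\lambda z+b$ from $v$ so that it vanishes at two words with distinct images $z_1,z_2$. If $z_\omega$ is not on the line through $z_1$ and $z_2$, the new $v_\omega$ is parallel to both $z_\omega-z_1$ and $z_\omega-z_2$, so it is zero. Such $\omega$ are dense, since $\mu$ gives no mass to lines. Hence $\dot z_\omega=X(z_\omega)$ for all $\omega$, where $X(z)=Y_*z+\lambda z+b$. Differentiating $z_{a\omega}=f_a(z_\omega)$ gives \eqref{trivial} on $\supp\mu$. This set spans $\R^d$ affinely, by Lemma \ref{subsystem}(ii). So $\dot u$ is trivial, a contradiction.
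\end{proof}

\subsection{Slices at finite scales}
For $s=(u,g)$ and $v\in\W^n$, let $\Sigma_n^\gamma(s,v;R)$ be $|\W|^{-n}\rho_0^{-kn}$ times the largest size of a subset of
\[
\{a\in\W^n:|\pi g(b_a-b_v)|\le R\rho_0^n\}
\]
that is $\gamma$-flat at $s$. This is upper semicontinuous in $s$. Put
\[
\vartheta_n(\gamma)=|\W|^{-n}\sum_{v\in\W^n}\int\Sigma_n^\gamma((u_0,g),v;5)\,dg,\qquad
\vartheta(\gamma)=\limsup_{n\to\infty}\vartheta_n(\gamma).
\]

\begin{lem}\label{finite}
We have $\vartheta(\infty)<\infty$, and $\vartheta(\gamma)\to0$ as $\gamma\to0$.
\end{lem}

\begin{proof}
Let $\Phi_n(g,x)$ be $\rho_0^{-kn}$ times the largest $\nu$-measure of a $2\gamma$-flat subset of $\{\omega:|\pi gz_\omega-x|\le7\rho_0^n\}$. For large $n$,
\[
\vartheta_n(\gamma)\le\iint\Phi_n(g,x)h_g(x)\,dx\,dg .
\]
The function $\Phi_n(g,\cdot)$ is bounded by a constant times the Hardy--Littlewood maximal function of $h_g$. This gives the first assertion, and an integrable majorant.

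For almost every $(g,x)$, the restriction of $\rho_0^{-kn}\nu$ to the above set converges weakly to a constant times $h_g(x)\sigma_{g,x}$. By compactness, $\limsup_n\Phi_n\le Ch_g\theta_\gamma$, where $\theta_\gamma(g,x)$ is the largest $\sigma_{g,x}$-measure of a $3\gamma$-flat set. By Lemma \ref{nonflat} and compactness again, $h_g\theta_\gamma\to0$ almost everywhere as $\gamma\to0$. The second assertion follows by dominated convergence.
\end{proof}

\subsection{Construction of $p_W$}
Given $\eta$, we choose constants in the following order.
\begin{itemize}
\item Put $c_1=6\vartheta(\infty)+1$. Take $\kappa\in(0,\eta)$ with $2(1+c_1)(\kappa/\eta)^\eta\le e^{-1}$, and $\gamma\in(0,1)$ with $6\vartheta(2\gamma)<\kappa$.
\item Take $n$ with $6\vartheta_n(\infty)<c_1$ and $6\vartheta_n(2\gamma)<\kappa$. It is also required to be large in terms of $\W$, $\eta$ and $\gamma$ in Section \ref{key}. Put $\rho=\rho_0^n$, and call the elements of $\B=\W^n$ \emph{blocks}.
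\item Take $\alpha\in(0,\eta/4)$ with $\rho^{4\alpha}\ge\max\{e^{-1},(1-\rho^4)^\eta\}$, and put $\beta=\alpha/(20(k+1))$.
\item Take $n'$ with $6\vartheta_{n'}(\infty)<c_1$ and $c_1^{1/n'}\le\rho_0^{-\beta}$.
\item Let $\ell$ be a large common multiple of $n$ and $n'$, with $2\le\rho_0^{-\beta\ell}$.
\end{itemize}

Let $w$ be a word whose length is divisible by $\ell$. Cut it into pieces $a_1,a_2,\dots$ of length $n$, and let $\operatorname{Av}_n^\gamma(s,w)$ be the average over $j$ of $\Sigma_n^\gamma(s_{a_1\cdots a_{j-1}},a_j;4)$. We call $w$ \emph{typical at $s$} if
\[
\operatorname{Av}_n^\infty(s,w)\le c_1,\qquad\operatorname{Av}_n^\gamma(s,w)\le\kappa,\qquad\operatorname{Av}_{n'}^\infty(s,w)\le c_1 .
\]
If $v$ is typical at $s$ and $w$ is typical at $s_v$, then $vw$ is typical at $s$. Typicality is invariant under left multiplication of $g$ by $G_0$.

\begin{lem}\label{weights}
If $\ell$ is large and $U$ is small, there are $r_0>0$ and smooth $G_0$-invariant weights $p_W\le2|\W|^{-\ell}$, $W\in\W^\ell$, with the following property. If $p_W(g)\ne0$, then $W$ is typical at $(u,g')$ whenever $u\in U$ and $\dist(g,g')\le r_0$.
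\end{lem}

\begin{proof}
The rotations of the words of length $n$ generate a subgroup of finite index in a dense subgroup of the connected group $G$. So the random walk they define has Haar measure as its only stationary measure, and its Ces\`aro averages equidistribute uniformly in the starting point. The same holds for $n'$.

Form the three averages at $(u_0,g)$ for a uniformly random $W\in\W^\ell$, with $5$ and $2\gamma$ in place of $4$ and $\gamma$. By upper semicontinuity, if $\ell$ is large, their expectations are less than $c_1/6$, $\kappa/6$ and $c_1/6$ for every $g$. By Markov's inequality, at least half of the words satisfy all three bounds. Because of the margins, these words are typical at every point near $(u_0,g)$. Patch together the uniform distributions on these sets of words by a finite partition of unity on $G$, and average over $G_0$.
\end{proof}

From now on
\[
m=\ell M/n,\qquad\delta=\rho^m,\qquad\mathsf{c}=|\B|^{-m}\delta^{-k},
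\]
and $w|j$ denotes the first $j$ blocks of $w\in\B^m$. Note that $2^M\le\delta^{-\beta}$.

\begin{lem}\label{count}
Let $t=(u,g)\in\X$ and $x\in\R^k$. Let $\mathcal{T}$ be the set of $w\in\B^m$ that are typical at $t$ and satisfy $|\pi gb_w-x|\le\delta$.
\begin{itemize}
\item[(a)] We have $\mathsf{c}|\mathcal{T}|\le\delta^{-\beta}$.
\item[(b)] Suppose that for some words $v$ a set $\mathcal{E}_v\subset\B$, which is $\gamma$-flat at $t_v$, has been marked. Say that $w$ \emph{enters} it if $w$ begins with $va$ for some $a\in\mathcal{E}_v$. Then at most $e^{-m}/\mathsf{c}$ words in $\mathcal{T}$ enter $\eta m$ or more marked sets.
\end{itemize}
\end{lem}

\begin{proof}
Take any nonempty $\mathcal{T}'\subset\mathcal{T}$, and let $\deg(v)$ be the number of children of $v$ in the tree of prefixes of $\mathcal{T}'$. Then $\sum_{w\in\mathcal{T}'}\prod_j\deg(w|j)^{-1}=1$, so
\[
|\mathcal{T}'|\le\max_{w\in\mathcal{T}'}\prod_j\deg(w|j).
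\]
If $va$ and $va'$ are in the tree, then $|\pi gO_v(b_a-b_{a'})|\le4\rho$. Hence $\deg(v)\le|\B|\rho^k\,\Sigma_n^\infty(t_v,a;4)$. If all the children of $v$ lie in $\mathcal{E}_v$, we may replace $\infty$ by $\gamma$.

For (b), fix $\lceil\eta m\rceil$ levels, which can be done in at most $2^m$ ways. Let $\mathcal{T}'$ consist of the words that enter a marked set at each of these levels. By typicality and the inequality of arithmetic and geometric means, $\mathsf{c}|\mathcal{T}'|\le(\kappa/\eta)^{\eta m}(1+c_1)^m\le(2e)^{-m}$. For (a), the same argument with pieces of length $n'$ gives $\mathsf{c}|\mathcal{T}|\le c_1^{\ell M/n'}\le\delta^{-\beta}$.
\end{proof}

\section{Proof of the key proposition}\label{key}

Throughout this section $M$ is large. Constants denoted by $C$ depend only on $\W$ and $d$; in particular they do not depend on $n$. We write $\mathrm{e}(\theta)=e^{2\pi i\theta}$. For $t=(u,g)$, $x\in\R^k$ and a word $v$, put
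\[
y_v=\delta^{-1}(x-\pi gb_v(u)).
\]

\subsection{Reduction to a single frequency}
Iterating \eqref{operator} gives
\[
F_M(t,x)=\sum_{w\in\B^m}p_w(t)\,\delta^{-k}\,\psi(t_w,y_w),
\]
where $p_w(t)$ is a product of $M$ weights. We have $p_w+|\nabla p_w|\lesssim m^22^M|\B|^{-m}$, and the maps $t\mapsto t_v$ have Lipschitz constants $\lesssim m$. Cover $\X$ by $\lesssim\delta^{-D\eta}$ balls of radius $\delta^\eta$, and fix one of them, $\mathcal{Q}$. By Lemma \ref{weights}, each $w$ for which $p_w$ does not vanish identically on $\mathcal{Q}$ is typical at every point of $\mathcal{Q}$.

Lemma \ref{count}(a) now gives Proposition \ref{key_prop}(a). It also shows that, on $\mathcal{Q}$, we may replace $p_w(t)\delta^{-k}\psi(t_w,\cdot)$ by its value $\psi_w$ at the centre of $\mathcal{Q}$. The total error is $\lesssim m^2\delta^{\eta-2\beta}$.

Put $L=\delta^{-20\beta}=\delta^{-\alpha/(k+1)}$. Fix a Schwartz function $\chi$ on $\R^k$ with $\chi(0)=1$ and Fourier support in the unit ball. Fourier inversion, applied to $\psi_w(y)/\chi(y/L)$, gives
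\[
\psi_w(y)=\chi(y/L)\int a_w(\xi)\,\mathrm{e}(\xi\cdot y)\,d\xi .
\]
Since $\psi_w$ is smooth and has integral zero,
\[
|a_w(\xi)|\lesssim\delta^{-\beta}\mathsf{c}\,\varpi(\xi),\qquad\varpi(\xi)=\min\{|\xi|+L^{-1},\,|\xi|^{-2k-1}\}.
\]
Therefore
\begin{gather*}
\Bigl|\sum_w\psi_w(y_w)\Bigr|\lesssim\delta^{-\beta}\int\varpi(\xi)\,|F^\xi(t,x)|\,d\xi,\\
F^\xi(t,x)=\sum_wc_w\,\mathrm{e}(\xi\cdot y_w)\,\chi(y_w/L).
\end{gather*}
The coefficients $c_w=c_w(\xi)$ do not depend on $(t,x)$, satisfy $|c_w|\le\mathsf{c}$, and vanish unless $w$ is typical throughout $\mathcal{Q}$. By Lemma \ref{count}(a), $|F^\xi|\lesssim L^k\delta^{-\beta}$.

\begin{claim}\label{claim}
Suppose $L^{-1+1/(2k+2)}\le|\xi|\le L$. Then the set
\[
Z_\xi=\{(t,x)\in\mathcal{Q}\times\R^k:|F^\xi(t,x)|>\delta^\alpha\}
\]
has measure at most $\delta^{P-O(\eta)}$.
\end{claim}

The integral of $\varpi$ over the remaining frequencies is $\lesssim L^{-k-1/2}$. So on $\mathcal{Q}\times\R^k$,
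\[
|F_M|\lesssim\delta^{8\beta}+\delta^{-\eta}\int\varpi(\xi)\,\mathbf{1}_{Z_\xi}\,d\xi ,
\]
where the integral is over the range in the claim. Markov's inequality and summation over $\mathcal{Q}$ then give Proposition \ref{key_prop}(b).

It remains to prove the claim, and we fix $\xi$ and the $c_w$. The idea is that $F^\xi$ can be large only if there is almost no cancellation at most vertices of the tree of words. Each such vertex determines the next digits of $t$ in $P$ independent directions.

\subsection{Majorants}
Let $\mathcal{H}$ be the Hilbert space of functions on $\R^k$ with Fourier support in the unit ball and
\[
\|h\|^2=\int|h(y)|^2(1+|y|)^{-2k-2}\,dy<\infty .
\]
Convolution with a fixed Schwartz function reproduces every $h\in\mathcal{H}$. Hence $|h(0)|\le C\|h\|$ and $\|\nabla h\|\le C\|h\|$. Define $R_yh=\mathrm{e}(\xi\cdot y)\,h(\cdot+y/L)$. Then $R_{y+y'}=R_yR_{y'}$, and
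\begin{equation}\label{R}
\|R_y-\mathrm{e}(\xi\cdot y)I\|\le e^{C|y|/L}-1,\qquad\|R_y\chi\|\le C(1+|y|/L)^{-k-1}.
\end{equation}
Since $L|\xi|\ge1$, we also have $\|\nabla_yR_yh\|\le C|\xi|\,\|R_yh\|$.

For $v\in\B^j$, $s=(u,g)\in\X$ and $y\in\R^k$, define
\[
\Gamma_v(s,y)=\sum_{w'\in\B^{m-j}}c_{vw'}\,R_{y-\rho^{j-m}\pi gb_{w'}(u)}\,\chi\ \in\mathcal{H}.
\]
Then $F^\xi(t,x)$ is the value of $\Gamma_\emptyset(t,x/\delta)$ at $0$. For $j<m$ we have the recursion
\begin{equation}\label{recursion}
\Gamma_v(s,y)=\sum_{a\in\B}\Gamma_{va}(s_a,y^a),\qquad y^a=y-\rho^{j-m}\pi gb_a(u).
\end{equation}
The map $s\mapsto s_a$ is a bijection of $\X$. Both it and its inverse have Lipschitz constant at most $Cn$.

The natural scale for $s$ at level $j$ is $1/\lambda_j$, where $\lambda_j=|\xi|\rho^{j-m}$. With a large constant $c_2$, depending only on $\W$ and $d$, we define
\[
\M_v(s,y)=\sup_{s'\in\X}\ e^{-\lambda_j\dist(s,s')}\max\Bigl\{\|\Gamma_v(s',y)\|,\ \frac{\|\nabla_s\Gamma_v(s',y)\|}{c_2\lambda_j}\Bigr\}.
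\]
Put $\tau=\lambda_j\dist(s,s')+|y-y'|/L$. From the definition and \eqref{R},
\begin{align}
\M_v(s',y')&\le e^{\lambda_j\dist(s,s')+C|y-y'|/L}\,\M_v(s,y),\label{regM}\\
\|\Gamma_v(s',y')-\mathrm{e}(\xi\cdot(y'-y))\Gamma_v(s,y)\|&\le C\tau\,\M_v(s,y)\qquad\text{if }\tau\le1.\label{regG}
\end{align}
For $j<m$ let $\M_v^+(s,y)=\sum_a\M_{va}(s_a,y^a)$.

\begin{lem}\label{loss}
We have $\M_v\le\M_v^+$. At any point where $\M_v>(1-\rho^4)\M_v^+$, we have $\|\Gamma_v\|\ge(1-C\rho^4)\M_v^+$.
\end{lem}

\begin{proof}
Move $s$ to $s'$, keeping $y$ fixed, and put $\tau=\lambda_j\dist(s,s')$. Then $s_a$ moves by at most $Cn\rho\tau/\lambda_{j+1}$, and $y^a$ by at most $C\tau/|\xi|$. Since $n\rho$ is small and $L|\xi|$ is large, \eqref{regM} gives $\M_v^+(s',y)\le e^{\tau/2}\M_v^+(s,y)$. By \eqref{recursion} and the chain rule,
\begin{align*}
\|\Gamma_v(s',y)\|&\le\M_v^+(s',y),\\
\|\nabla_s\Gamma_v(s',y)\|&\le(Cn\rho c_2+C)\lambda_j\M_v^+(s',y)\le\tfrac12c_2\lambda_j\M_v^+(s',y),
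\end{align*}
where we first choose $c_2$ and then $n$. This proves the first assertion.

If $\M_v(s,y)>(1-\rho^4)\M_v^+(s,y)$, the gradient term cannot be responsible. So there is $s'$ with $e^{-\tau}\|\Gamma_v(s',y)\|>(1-\rho^4)\M_v^+(s,y)$. This forces $e^{-\tau/2}>1-\rho^4$, so $\tau\le C\rho^4$. Now apply \eqref{regG}.
\end{proof}

\subsection{Resonances}
When $\M_v^+(s,y)>0$, define a probability vector on $\B$ by
\[
q_a=\M_{va}(s_a,y^a)/\M_v^+(s,y).
\]
Blocks with $q_a=0$ are ignored below; by \eqref{regM}, this condition does not depend on $(s,y)$. We call $(s,y)$ \emph{resonant} for $v$ if
\begin{itemize}
\item[(i)] $\M_v(s,y)>(1-\rho^4)\M_v^+(s,y)$, and
\item[(ii)] no set that is $\gamma$-flat at $s$ has $q$-mass greater than $1/2$.
\end{itemize}

\begin{lem}\label{rigid}
Let $v\in\B^j$ with $\lambda_j\ge1$, and let $(s,y)$ be resonant for $v$. There is a $P$-dimensional subspace of $\R^D$ with the following property. Suppose that $(s',y')$ is also resonant for $v$, and that
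\[
\lambda_j\dist(s,s')+|\xi||y-y'|\le Cn\rho .
\]
Write $s'=\exp_s\Delta$ with $|\Delta|=\dist(s,s')$. Then the projection of $\lambda_j\Delta$ to this subspace has length at most $C'n^2\rho^2/\gamma$, where $C'$ depends only on $C$, $\W$ and $d$.
\end{lem}

\begin{proof}
Put $Z_a=\Gamma_{va}(s_a,y^a)/\M_{va}(s_a,y^a)$ and $Z=\sum q_aZ_a$. Then $\|Z_a\|\le1$, while $\|Z\|\ge1-C\rho^4$ by Lemma \ref{loss}. Hence
\[
\sum q_a\|Z_a-Z\|^2\le C\rho^4 .
\]
The same holds for the corresponding objects $q_a'$, $Z_a'$, $Z'$ at $(s',y')$.

We have $\lambda_{j+1}\dist(s_a,s'_a)\le Cn^2\rho^2$. We also have $|y^a-y'^a|/L\le\rho^2$, because $L|\xi|\to\infty$ as $M\to\infty$. Put $\theta_a=\xi\cdot(y'^a-y^a)$. By \eqref{regM} and \eqref{regG}, we get $q_a\le2q'_a$ and $\|Z'_a-\mathrm{e}(\theta_a)Z_a\|\le Cn^2\rho^2$. Thus $\sum q_a\|\mathrm{e}(\theta_a)Z-Z'\|^2\le Cn^4\rho^4$, and so
\[
\sum_{a,a'}q_aq_{a'}|\mathrm{e}(\theta_a)-\mathrm{e}(\theta_{a'})|^2\le Cn^4\rho^4 .
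\]
Since $|\theta_a|\le Cn\rho$ is small, the variance of $\theta_a$ under $q$ is at most $Cn^4\rho^4$.

Write $J_a=J_{s,\xi/|\xi|}(a)$. By Taylor's theorem,
\[
\theta_a=\xi\cdot(y'-y)-\langle J_a,\lambda_j\Delta\rangle+\text{error},
\]
with error at most $C\lambda_j|\Delta|^2\le Cn^2\rho^2$. So the variance of $\langle J_a,\lambda_j\Delta\rangle$ is also at most $Cn^4\rho^4$.

The covariance matrix of $J_a$ under $q$ has at least $P$ eigenvalues that are at least $\gamma^2/(2D)$. Otherwise the mean square distance of $J_a$ from some affine subspace of dimension $P-1$ would be less than $\gamma^2/2$, and Chebyshev's inequality would contradict (ii). The span of the top $P$ eigenvectors has the required property.
\end{proof}

Given $(t,x)$, we call $w\in\B^m$ a \emph{resonant word} if $(t_v,y_v)$ is resonant for $v$ for at least $(1-13\eta)m$ of the prefixes $v=w|j$, $0\le j<m$.

\begin{lem}\label{EK}
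Fix $w\in\B^m$ and $y_*\in\R^k$. The set of $t=(u,g)\in\X$ such that $w$ is resonant for $(t,\ \pi gb_w(u)+\delta y_*)$ has measure at most $\delta^{P-O(\eta)}$.
\end{lem}

\begin{proof}
We have $\lambda_j\ge1$ for $j\le(1-\eta)m$. Fix a set $\mathcal{J}$ of at least $(1-14\eta)m$ such levels. Let $Z$ be the set of $t$ for which resonance occurs at every level in $\mathcal{J}$. Let $\mathcal{N}_j$ be the least number of sets of diameter at most $\rho^2/\lambda_j$ that cover $Z_j=\{t_{w|j}:t\in Z\}$. Then $\mathcal{N}_m\lesssim L^D$.

Let $v=w|j$ and $w=vw'$. If $t_v=(u,g')$, then
\[
y_v=y_*+\rho^{j-m}\pi g'b_{w'}(u).
\]
So $y_v$ is a function of $t_v$, with Lipschitz constant at most $C\lambda_j/|\xi|$. A subset of $Z_{j+1}$ of diameter at most $\rho^2/\lambda_{j+1}=\rho/\lambda_j$ pulls back to a subset of $Z_j$ of diameter at most $Cn\rho/\lambda_j$. The latter can always be covered by $(Cn/\rho)^D$ sets of diameter $\rho^2/\lambda_j$. If $j\in\mathcal{J}$, Lemma \ref{rigid} shows that $(Cn/\rho)^{D-P}(Cn^2/\gamma)^P$ sets suffice.

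We take $n$ so large that $(Cn^2/\gamma)^D\le\rho^{-\eta}/2$. Then
\[
\mathcal{N}_0\lesssim L^D\,2^{-m}\,\delta^{-D-\eta}\rho^{P|\mathcal{J}|}.
\]
Since $1/\lambda_0\le L\delta$, the measure of $Z$ is $\lesssim L^{2D}2^{-m}\delta^{P(1-14\eta)-\eta}$. Now sum over the at most $2^m$ choices of $\mathcal{J}$.
\end{proof}

\subsection{Proof of Claim \ref{claim}}
Fix $(t,x)\in Z_\xi$, and evaluate $\M_v$, $\M_v^+$ and $q$ at $(t_v,y_v)$. This is consistent with \eqref{recursion}, since $(y_v)^a=y_{va}$. We have $\M_\emptyset\gtrsim\delta^\alpha$. Let $\mathbb{P}$ be the law of the random word in $\B^m$ whose blocks are chosen successively with the probabilities $q_a$. Telescoping gives
\[
\mathbb{P}(w)=\frac{\M_w}{\M_\emptyset}\prod_{j<m}\frac{\M_{w|j}}{\M^+_{w|j}}.
\]
At the last level $\Gamma_w(s,y)=c_wR_y\chi$ does not depend on $s$. Let $l(w)$ be the number of prefixes of $w$ at which (i) fails. By \eqref{R} and Lemma \ref{loss},
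\begin{equation}\label{law}
\mathbb{P}(w)\lesssim\delta^{-\alpha}\,|c_w|\,(1+|y_w|/L)^{-k-1}\,(1-\rho^4)^{l(w)}.
\end{equation}
At each $v$ where (ii) fails, mark one $\gamma$-flat set of $q$-mass greater than $1/2$.

We sum \eqref{law} over unit balls of values of $y_w$, applying Lemma \ref{count} to each ball. By the choice of $\alpha$, this gives
\begin{align*}
\mathbb{P}(|y_w|>\delta^{-\eta})&\lesssim\delta^{-\alpha-\beta}L^{k+1}\delta^\eta\le\delta^\alpha,\\
\mathbb{P}(l(w)\ge\eta m)&\lesssim\delta^{-\alpha-\beta}L^k(1-\rho^4)^{\eta m}\le\delta^\alpha,\\
\mathbb{P}(w\text{ enters at least }\eta m\text{ marked sets})&\lesssim\delta^{-\alpha}L^ke^{-m}\le\delta^\alpha .
\end{align*}
Whenever (ii) fails at a prefix, the random word enters the marked set with conditional probability greater than $1/2$. So the expected number of failures of (ii) is at most twice the expected number of marked sets entered, and hence at most $3\eta m$. With probability at least $3/4$ there are at most $12\eta m$ such failures.

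Altogether, with probability at least $1/2$ the word $w$ is resonant and $|y_w|\le\delta^{-\eta}$. By \eqref{law}, the number of such words is $\gtrsim\delta^\alpha/\mathsf{c}$. This holds for every $(t,x)\in Z_\xi$, so
\[
|Z_\xi|\lesssim\delta^{-\alpha}\mathsf{c}\sum_{w\in\B^m}\bigl|\{(t,x):w\text{ is resonant and }|y_w|\le\delta^{-\eta}\}\bigr| .
\]
Change variables from $x$ to $y_w$. By Lemma \ref{EK}, each term is $\lesssim\delta^k\delta^{-k\eta}\delta^{P-O(\eta)}$. Since $\mathsf{c}|\B|^m\delta^k=1$, we obtain $|Z_\xi|\le\delta^{P-O(\eta)}$. This proves Claim \ref{claim}, and with it Proposition \ref{key_prop}. \qed

\end{document}
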